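\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\title[Inelasticity of soliton collisions for NLS]{Inelasticity of soliton collisions for nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two spectrally stable solitary waves of the nonlinear Schr\"odinger equation never collide elastically in space dimension $d\geq2$. The solution which is a pure sum of two solitons as $t\to-\infty$ ejects mass in every direction of a hemisphere, at least as fast as the solitons approached each other. This holds for all sizes, speeds, phases and impact parameters, and for a general saturated nonlinearity, hence for bounded solutions with an arbitrary one. In dimension 1 the cubic equation is a counterexample. There, we prove inelasticity for solitons of distinct frequencies and all but a discrete set of speeds, provided the narrower soliton has no edge resonance; a mild rate of convergence is part of the statement if the nonlinearity is cubic at the origin. The proof detects the collision through a singularity of the Fourier transform of the solution at a complex frequency.
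\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nonlinear Schr\"odinger equations and their solitons}
We study the equation
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu+\Delta u+N(u)=0,\qquad N(u)=g(|u|^2)u,\qquad x\in\R^d,
\end{equation}
where $g$ is smooth, real-valued, and satisfies
\begin{align}
\tag{H1}\label{H1}& g(s)=g_ns^n+O(s^{n+1})\ \mbox{ as $s\to0$, for some $n\geq1$ and $g_n\neq0$},\\
\tag{H2}\label{H2}& \mbox{the first and second derivatives of $N:\mathbb C\to\mathbb C$ are bounded.}
\end{align}
The saturable nonlinearity $g(s)=s/(1+s)$ is an example. By \eqref{H2} and the conservation of mass and energy, all $H^1$ solutions are global and bounded in $H^1$. Any $g$ satisfying \eqref{H1} can be made constant for large $s$. Therefore, our results also apply to the solutions in $L^\infty(\R\times\R^d)$ of the cubic equation, of the cubic-quintic equation, and so on.

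A \emph{profile} is a nonzero, real, radial $H^1$ solution of $-\Delta Q+a^2Q=N(Q)$, with $a>0$; see \cite{BL} for existence. By the radial ODE, it is smooth and
\begin{equation}\label{tail}
Q(x)=(c+o(1))\,|x|^{-\frac{d-1}2}e^{-a|x|}\quad\mbox{as $|x|\to\infty$},\qquad c\neq0,
\end{equation}
with the corresponding upper bound for its derivatives. If $d=1$, the error $Q-ce^{-a|x|}$ is $O(e^{-3a|x|})$. Each profile generates solitons of frequency $a^2$ and velocity $2v$,
\begin{equation}\label{soliton}
e^{i(v\cdot x+(a^2-|v|^2)t+\gamma)}Q(x-2vt-x_0).
\end{equation}

\subsection{Stability and interaction of solitary waves}
The dynamics near a single soliton is understood in many cases. In dimension 1, following Buslaev and Perelman \cite{BP} and Krieger and Schlag \cite{KS}, Collot and Germain \cite{CG} proved asymptotic stability with modified scattering for a general nonlinearity, in the absence of internal modes and edge resonances. See \cite{LL,Martel24} for cases where these are present, and \cite{Germain} for a review. Among the open directions listed in \cite{CG} is the interaction between solitons, which is our subject.

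Solutions which converge to a sum of solitons in one time direction were constructed by Merle \cite{Merle}, Martel and Merle \cite{MM06}, and C\^ote, Martel and Merle \cite{CMM}; see C\^ote and Friederich \cite{CF} for uniqueness. The basic question is how such a solution behaves in the other time direction. For the cubic equation on the line, Zakharov and Shabat \cite{ZS} found that the collision is \emph{elastic}: the same solitons come out, and nothing else. This is expected to be peculiar to integrable equations, see the survey \cite{MartelICM}.

For non-integrable Schr\"odinger equations, collisions have been described in asymptotic regimes: fast solitons by Abou Salem, Fr\"ohlich and Sigal \cite{AFS}, a small soliton hitting a large one by Perelman \cite{Perelman}, and slow solitons of equal mass by Moutinho \cite{Moutinho}. We are not aware of a proof, for any such equation, that a two-soliton cannot be pure at both $t=-\infty$ and $t=+\infty$.

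\subsection{Spectrum of the linearized operator}
Writing $u=e^{ia^2t}(Q+h)$, the linearized equation for $(h,\bar h)^\top$ is $i\partial_t(h,\bar h)^\top=\HH(h,\bar h)^\top$, with
$$
\HH=\begin{pmatrix}-\Delta+a^2-W_+&-W_-\\ W_-&\Delta-a^2+W_+\end{pmatrix},\qquad W_-=g'(Q^2)Q^2,\quad W_+=g(Q^2)+W_-.
$$
The profile is \emph{spectrally stable} if the spectrum of $\HH$ on $L^2$ is real. This is the case for ground states satisfying the usual orbital stability condition \cite{Weinstein}. By the spectral mapping theorem of \cite{GJLS}, spectral stability implies
\begin{equation}\label{group}
\|e^{it\HH}\|_{L^2\to L^2}\lesssim_\varepsilon e^{\varepsilon|t|}\qquad\mbox{for all $\varepsilon>0$.}
\end{equation}
Internal modes are allowed throughout. In dimension 1 we say, as in \cite{CG}, that $Q$ has \emph{no edge resonance} if $\HH\Psi=a^2\Psi$ has no nonzero bounded solution.

\subsection{Main results}
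Let $Q_1,Q_2$ be spectrally stable profiles with decay rates $a_1\leq a_2$. By the symmetries of \eqref{NLS}, any two solitons with these profiles and distinct velocities can be put in the form
$$
R_1=e^{i(v\cdot x+(a_1^2-|v|^2)t+\gamma)}Q_1(x-2vt-x_0),\qquad R_2=e^{ia_2^2t}Q_2(x),
$$
with $v\neq0$, and $x_0$, $\gamma$ arbitrary. By Proposition \ref{incoming} below, there is a unique $H^1$ solution $u$ such that $\|u-R_1-R_2\|_{L^2}$ decays exponentially as $t\to-\infty$. We call it the \emph{incoming two-soliton}.

\begin{theorem}\label{thm1}
Let $d\geq2$ and assume \eqref{H1}, \eqref{H2}. For every unit vector $e$ with $e\cdot v>0$ and every $K<|v|$, the incoming two-soliton satisfies
\begin{equation}\label{eject}
\limsup_{t\to+\infty}\int_{e\cdot x>2Kt}|u(t,x)|^2\,dx>0.
\end{equation}
\end{theorem}

Nothing is assumed on the outcome of the collision, and there is no small parameter.

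\begin{theorem}\label{thm2}
Let $d=1$ and assume \eqref{H1}, \eqref{H2}. Suppose that $a_1<a_2$ and that $Q_2$ has no edge resonance. There is a set $\mathcal Z$ without accumulation point in $(0,\infty)$, depending only on $g,Q_1,Q_2$, such that the following holds if $|v|\notin\mathcal Z$, $e=-v/|v|$ and $K<|v|$.
\begin{itemize}
\item[(i)] The norm $\|u(t)\|_{L^2(e\cdot x>2Kt)}$ is not $O(t^{-\sigma})$ as $t\to+\infty$, for any $\sigma>\frac12$.
\item[(ii)] If $n\geq2$, then \eqref{eject} holds.
\end{itemize}
\end{theorem}

The solitons of the cubic equation have an edge resonance and collide elastically, so the spectral hypothesis cannot be dropped. It is one of the hypotheses of the stability theorem of \cite{CG}, where examples are discussed.

Let us say that the collision is \emph{elastic} if $\|u-R_1^+-R_2^+\|_{H^1}\to0$ as $t\to+\infty$, where $R_1^+,R_2^+$ are solitons \eqref{soliton} with profiles $Q_1,Q_2$, distinct velocities, and arbitrary positions and phases.

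\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] In the setting of Theorem \ref{thm1}, the collision is not elastic. If $d\geq3$, then $u$ does not converge in $L^2$ as $t\to+\infty$ to a sum of at most two solitons, whatever their profiles.
\item[(ii)] In the setting of Theorem \ref{thm2}, the collision is not elastic if $n\geq2$. If $n=1$, it is not elastic with a rate of convergence $O(t^{-\sigma})$, $\sigma>\frac12$.
\end{itemize}
\end{corollary}

\subsection{Related models: Korteweg-de Vries and wave equations}
Inelasticity was proved by Martel and Merle for the quartic gKdV equation, for solitons of very different or nearly equal sizes \cite{MM11a,MM11b}, and by Mu\~noz \cite{Munoz} for more general nonlinearities and small solitons. The works closest to ours are \cite{MM15}, on the quartic gKdV equation with a condition on the speeds, and \cite{MM18}, on the energy critical wave equation in dimension 5. We take from them the general plan: compute a spatial tail of the multi-soliton from one end of time, and show that purity at the other end forbids it. They transport this information across the collision by the monotonicity formulas of gKdV and by channels of energy, respectively. Neither tool is available for \eqref{NLS}.

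\subsection{Challenges and ideas of the proof}
The collision is a large data phenomenon, and we never attempt to describe it.

\medskip\noindent\emph{Scattering of a tail.} Near the origin and for $t\to-\infty$, the tail of $R_1$ is a plane wave with complex wave number $k=|v|+ia_1$. It is scattered by $R_2$ according to the generalized eigenfunctions of $\HH$, continued to complex energies. In Duhamel's formula from $t=-\infty$, this makes $\widehat u(t,\zeta)$ singular on the complex quadric $\zeta\cdot\zeta=k^2$, with a coefficient given by the scattering amplitude.

\medskip\noindent\emph{Analyticity from the future.} Suppose that no mass is ejected in the direction $e$. Duhamel's formula from $t=+\infty$ then shows that $\widehat u(t,\zeta)$ is analytic near $\zeta=ke$, since $N(u)$ decays faster in space than $u$. The difficulty is to obtain exponential decay in space from a purely qualitative hypothesis. We first reach a polynomial rate through a virial identity with a convex homogeneous weight, as in the propagation estimates of \cite{Graf}. We then improve it by integrating fast waves from the future and slow waves from the past, an idea used on bounded time intervals in the unique continuation theory of \cite{KPV,IK}.

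\medskip\noindent\emph{The amplitude does not vanish.} If $d\geq2$, the first Born term is singular at a complex scattering angle where the remainder is still analytic. This is the mechanism behind Lehmann's ellipses \cite{Lehmann}, and it works at every speed. If $d=1$, we use instead that reflection is total at the edge of the spectrum.

\subsection{Perspectives}
The result in dimension 1 is less complete than in higher dimension. We do not treat equal frequencies, we do not know whether $\mathcal Z$ can be taken empty, and we need a rate when $n=1$. In all dimensions, a quantitative lower bound in \eqref{eject} remains open, as does the case of three or more solitons.

\subsection{Organization of the article}
Section \ref{secscat} develops the scattering theory of $\HH$ at complex energies. The incoming two-soliton is constructed and expanded in Section \ref{secinc}. Section \ref{secdecay} derives exponential decay from the absence of ejection. The main results are proved in Section \ref{secsing}.

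\section{Notations}

\subsection{Miscellaneous}
We write $A\lesssim B$ if $A\leq CB$, where $C$ may depend on $g$, on the solitons, and on fixed parameters such as $e$ and $K$. The $L^2(\R^d)$ norm is $\|\cdot\|$. Coordinates are chosen so that $x=(x_1,x')$ with $x_1=e\cdot x$. For complex $\zeta$ we set $\zeta^2=\zeta\cdot\zeta$ and
$$
\widehat f(\zeta)=\int e^{-i\zeta\cdot x}f(x)\,dx.
$$
\emph{Boosting by $K$} means replacing $f$ by $e^{-i(Kx_1+K^2t)}f(t,x+2Kte)$. This preserves \eqref{NLS} and turns the plane $x_1=2Kt$ into $x_1=0$.

Let $q=2+\frac4d$ and, for $D\subset\R^{1+d}$,
$$
\|f\|_{S(D)}=\|\mathbf 1_Df\|_{L^\infty_tL^2_x}+\|f\|_{L^q(D)}.
$$
The Strichartz estimates \cite{Cazenave} bound the $S$ norm of a solution of $(i\partial_t+\Delta)f=F$ by its data in $L^2$ and by $F$ in $L^1_tL^2_x+L^{q'}_{t,x}$. Since $H^1\subset L^r$ for some $r>q$, a function which is bounded in $H^1$ has its $L^q$ norm on any set controlled by a positive power of its $L^2$ norm on that set.

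The real-linear differential of $N$ is denoted $N'$. By \eqref{H1} and \eqref{H2}, we have $|N(u)|\lesssim\min(|u|,|u|^{2n+1})$ and $|N''(u)|\lesssim\min(1,|u|)$. In particular,
\begin{equation}\label{crit}
|N(u)|\lesssim|u|^{q-1}\qquad\mbox{if $d\geq2$ or $n\geq2$.}
\end{equation}

\subsection{The two solitons}
We set
\begin{gather*}
a=a_1,\qquad \nu=|v|,\qquad e_0=v/\nu,\qquad k=\nu+ia,\qquad E=a_2^2+k^2,\\
X(t)=2vt+x_0,\qquad m(t)=|t|^{-\frac{d-1}2}e^{2a\nu t},\qquad R=R_1+R_2,\qquad w=u-R.
\end{gather*}
For $t\leq-1$, \eqref{tail} and the inequality $|x-X|\geq e_0\cdot(x-X)$ give
\begin{equation}\label{R1R2}
|R_1R_2|\lesssim m(t),\qquad |R_1|\lesssim m(t)\langle x\rangle^{\frac{d-1}2}e^{-ae_0\cdot x}.
\end{equation}
Moreover, locally uniformly in $x$ as $t\to-\infty$,
\begin{equation}\label{plane}
R_1=(1+o(1))A(t)e^{ia_2^2t}e^{ike_0\cdot x},\qquad A(t)=A_0|t|^{-\frac{d-1}2}e^{-iEt},\quad A_0\neq0.
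\end{equation}
Note that $|A|=|A_0|m$. The interaction term is
\begin{equation}\label{inter}
\mathcal I=N(R)-N(R_1)-N(R_2)=N'(R_2)R_1+N'(R_1)R_2+O(|R_1R_2|^2).
\end{equation}
Indeed, the remainder is a smooth function of $(R_1,R_2)$ which vanishes to second order on $\{R_1=0\}$ and on $\{R_2=0\}$. In particular $|\mathcal I|\lesssim m(|R_1|+|R_2|)$.

\section{Scattering theory at complex energies}\label{secscat}

\subsection{Generalized eigenfunctions}
In this section $\HH$ and $W_\pm$ are associated to $Q_j$, and $k$ is any complex number with $\Re k>0$ and $\Im k>0$. Then $E=a_j^2+k^2$ is in the resolvent set of $\HH$. The potentials are $O(e^{-\mu|x|})$, with $\mu=2na_j$. For $\zeta^2=k^2$ and $|\Im\zeta|<\mu$, let
\begin{equation}\label{Psi}
\Psi_\zeta=\begin{pmatrix}\alpha\\ \beta\end{pmatrix}=\begin{pmatrix}e^{i\zeta\cdot x}\\0\end{pmatrix}+(\HH-E)^{-1}\begin{pmatrix}W_+e^{i\zeta\cdot x}\\-W_-e^{i\zeta\cdot x}\end{pmatrix}.
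\end{equation}
The last term belongs to all Sobolev spaces. The equation $\HH\Psi_\zeta=E\Psi_\zeta$ holds, and reads
\begin{equation}\label{system}
\begin{aligned}
(-\Delta-k^2)\alpha&=\Phi_\zeta:=W_+\alpha+W_-\beta,\\
(-\Delta+2a_j^2+k^2)\beta&=\Phi^*_\zeta:=W_-\alpha+W_+\beta.
\end{aligned}
\end{equation}
The \emph{scattering amplitude} is
\begin{equation}\label{Born}
\widehat{\Phi_\zeta}(\zeta')=\widehat{W_+}(\zeta'-\zeta)+\mathcal B(\zeta',\zeta),
\end{equation}
where $\mathcal B$ is the contribution of the last term in \eqref{Psi}. For fixed $E$, the boundedness of the resolvent on $L^2$ shows that $\mathcal B$ is holomorphic on the set $\{|\Im\zeta|<\mu,\ |\Im\zeta'|<\mu\}\subset\mathbb C^{2d}$.

\subsection{Dimension two and higher}

\begin{lemma}\label{amplitude}
Let $d\geq2$ and $\Im k\leq a_j$, and let $e,e_0$ be unit vectors with $e\cdot e_0>0$. The analytic function
$$
\xi'\mapsto\widehat{\Phi_{ke_0}}\Big(\sqrt{k^2-\xi'^2},\,\xi'\Big),
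$$
defined for $\xi'\in e^\perp$ close to $0$, does not vanish identically.
\end{lemma}

\begin{proof}
The function is well defined since $\Im k\,|e-e_0|<\mu$. If it vanished for real $\xi'$, it would vanish for complex $\xi'$. Then $\widehat{\Phi_{ke_0}}(k\tilde e)=0$ for all real unit vectors $\tilde e$ close to $e$. Fix orthonormal vectors $e',e''$ and set
$$
\mathfrak a(\tau)=\widehat{\Phi_\zeta}(\zeta'),\qquad \zeta=\rho e''+\tau e',\quad \zeta'=\rho e''-\tau e',\quad \rho=\sqrt{k^2-\tau^2}.
$$
By rotation invariance, $\mathfrak a(ks)=0$ for $s$ in a subinterval of $(0,1/\sqrt2)$.

We continue $\mathfrak a$ along the segment $\tau=ks$ down to $\tau=0$, and then along $\tau=iy$, $0\leq y\leq\mu/2$. On this path $k^2-\tau^2$ stays in the upper half plane. On the first segment, $|\Im\zeta|=|\Im\zeta'|=\Im k$. On the second one, $\Im\rho\leq\Im k$, so that
$$
|\Im\zeta|^2=|\Im\zeta'|^2\leq a_j^2+\mu^2/4<\mu^2.
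$$
Thus $\mathcal B$ is holomorphic along the whole path, and the first term in \eqref{Born} is holomorphic except perhaps at the endpoint. It follows that $\mathfrak a\equiv0$, and that
$$
y\mapsto\int W_+(x)e^{-2y\,e'\cdot x}\,dx=-\mathcal B
$$
extends holomorphically to a neighborhood of $y=\mu/2$. So does the integral over the half space $e'\cdot x\leq-L$, for any $L$.

On the other hand, $W_+\sim(n+1)g_nQ_j^{2n}$ at infinity. For large $L$, the latter integral is therefore the Laplace transform of a function of constant sign, and by \eqref{tail} its abscissa of convergence is $y=\mu/2$. By Landau's theorem \cite[Chapter II, Theorem 5b]{Widder}, such a Laplace transform is singular at its abscissa of convergence. This is a contradiction.
\end{proof}

\subsection{Dimension one}
Let $(\alpha,\beta)=\Psi_{-k}$ and $\Phi=\Phi_{-k}$. By \eqref{system},
\begin{equation}\label{LS}
\alpha=e^{-ikx}+\frac i{2k}\int e^{ik|x-y|}\Phi(y)\,dy,\qquad \beta=\frac1{2k'}\int e^{-k'|x-y|}\Phi^*_{-k}(y)\,dy,
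\end{equation}
where $k'=\sqrt{2a_j^2+k^2}$. The transmission and reflection coefficients
$$
\mathfrak t_j(k)=1+\frac i{2k}\widehat\Phi(-k),\qquad \mathfrak r_j(k)=\frac i{2k}\widehat\Phi(k)
$$
are holomorphic for $\Im k<2a_j$ and $\Im k<a_j$, respectively.

\begin{lemma}\label{oned}
\begin{itemize}
\item[(i)] Uniformly for $k$ in compact subsets of $\{\Re k>0,\ 0<\Im k\leq a_j\}$, the function $e^{ikx}(\alpha,\beta)$ is bounded on $\R$ and tends to $(\mathfrak t_j(k),0)$ as $x\to-\infty$.
\item[(ii)] The function $\mathfrak t_j$ does not vanish identically.
\item[(iii)] If $Q_j$ has no edge resonance, $\mathfrak r_j$ does not vanish identically.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) follows from \eqref{LS}, since $|\Phi|+|\Phi^*_{-k}|\lesssim e^{-2a_j|y|}(1+e^{y\Im k})$ and $\Re k'>a_j$.

Let $\Re k\to\infty$ with $\Im k<a_j$ fixed. The kernels in \eqref{LS} are $O(|k|^{-1})$, so $(\alpha-e^{-ikx},\beta)\to0$ uniformly and $\mathfrak t_j\to1$. This proves (ii).

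Assume that $\mathfrak r_j\equiv0$. For small $k$, multiply $(\alpha,\beta)$ by a constant so that $\sup e^{-a_j|x|/2}(|\alpha|+|\beta|)=1$. By \eqref{LS}, $\beta=O(e^{-a_j|x|})$ and
$$
\alpha'+ik\alpha=-\int_{-\infty}^xe^{ik(x-y)}\Phi\,dy=\int_x^\infty e^{ik(x-y)}\Phi\,dy=O(e^{-a_j|x|}),
$$
uniformly in $k$. Hence $|\alpha|\lesssim e^{|k||x|}$, and the supremum is attained in a fixed compact set. Along a sequence $k\to0$, the functions $(\alpha,\beta)$ converge locally uniformly to a nonzero bounded solution of $\HH\Psi=a_j^2\Psi$. This proves (iii).
\end{proof}

\section{The incoming two-soliton}\label{secinc}

From now on, $k=\nu+ia$ again.

\subsection{A linear estimate}

\begin{lemma}\label{linear}
Let $\theta,C_0>0$. There exist $T_0<0$ and $\varepsilon_0,C>0$ with the following property. Let $T\leq T_0$, and let $r\in C((-\infty,T];L^2)$ solve
$$
(i\partial_t+\Delta+N'(R)+B)r=H,
$$
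where $B(t,x)$ is real-linear, $|B|\leq C_0$ and $\|B(t)\|\leq\varepsilon_0$. If $e^{-\theta t}\|r(t)\|\to0$ as $t\to-\infty$, then
$$
\|r(t)\|\leq C\sup_{t'\leq t}e^{\theta(t-t')}\|H(t')\|\qquad\mbox{for $t\leq T$.}
$$
\end{lemma}

\begin{proof}
Otherwise, there are $r_l,B_l,H_l$ and times $t_l\to-\infty$ such that $B_l\to0$ in $L^\infty_tL^2_x$ and the inequality fails at $t_l$ with $C=l$. Decreasing $t_l$, we can assume that the maximum of $e^{-\theta t}\|r_l(t)\|$ over $t\leq t_l$ is attained at $t_l$. Divide by $\|r_l(t_l)\|$ and set $s=t-t_l$. Then
$$
\|r_l(0)\|=1,\qquad \|r_l(s)\|\leq e^{\theta s},\qquad \|H_l(s)\|\leq l^{-1}e^{\theta s}\qquad\mbox{for $s\leq0$.}
$$
The potentials are bounded, so $r_l$ is bounded in $L^q_{s,x}$ on bounded time intervals. Distinguishing whether $|B_l|\leq\varepsilon$ or not, we see that $B_lr_l\to0$ in $L^2_{s,x}$ on such intervals.

Use the symmetries to bring $R_j$ to rest at the origin, with phase zero at $s=0$. In this frame $r_l$ is bounded in $L^2_{\rm loc}H^{1/2}_{\rm loc}$ by local smoothing \cite{CS}, and $\partial_sr_l$ is bounded in $H^{-2}$. A subsequence thus converges in $L^2_{\rm loc}$. The limit solves the linearized equation around $e^{ia_j^2s}Q_j$, and has norm at most $e^{\theta s}$. It vanishes by \eqref{group}. Hence $R_jr_l\to0$ in $L^2_{s,x}$ on bounded time intervals, for $j=1,2$. By the mass identity and dominated convergence in $s$,
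$$
1=\|r_l(0)\|^2\lesssim\int_{-\infty}^0\int\big(|R|^2+|B_l|\big)|r_l|^2+|H_l||r_l|\,dx\,ds\longrightarrow0,
$$
which is absurd.
\end{proof}

\subsection{Existence and asymptotics}
The existence statement below is classical for ground states \cite{MM06}. What we need is the sharp rate and the leading term.

Let $(\alpha,\beta)=\Psi_{ke_0}$, $\Phi=\Phi_{ke_0}$ and $\Phi^*=\Phi^*_{ke_0}$ be associated to $Q_2$, and set
$$
P_2=e^{ia_2^2t}\big(A(t)(\alpha-e^{ike_0\cdot x})+\overline{A(t)}\,\overline\beta\big).
$$
If $a_1=a_2$, let $P_1$ be the function obtained by exchanging the roles of the two solitons; it is centered at $X(t)$. If $a_1<a_2$, let $P_1=0$.

\begin{proposition}\label{incoming}
There is a unique $H^1$ solution $u$ of \eqref{NLS} such that $\|u-R\|$ decays exponentially as $t\to-\infty$. It satisfies
\begin{equation}\label{wexp}
\|w(t)\|\lesssim m(t),\qquad \|w-P_1-P_2\|=o(m(t))\qquad\mbox{as $t\to-\infty$.}
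\end{equation}
\end{proposition}

\begin{proof}
The equation for $w$ is
$$
(i\partial_t+\Delta+N'(R)+B)w=-\mathcal I,\qquad B=\int_0^1\big(N'(R+sw)-N'(R)\big)ds,
$$
with $|B|\lesssim\min(1,|w|)$ and $\|\mathcal I\|\lesssim m$. We apply Lemma \ref{linear} with a small $\theta<2a\nu$.

\step{Existence and uniqueness.} Let $u_l$ be the solution with $u_l(-l)=R(-l)$, and extend $w_l=u_l-R$ by zero for $t<-l$. The lemma and a continuity argument give $\|w_l\|\lesssim m$ on a half line independent of $l$. Applied to differences, the lemma shows that $(w_l)$ is a Cauchy sequence, and it also gives uniqueness. The limit is in $H^1$, because $u_l$ is uniformly bounded in $H^1$.

\step{The leading term.} By \eqref{R1R2}, \eqref{plane} and dominated convergence,
$$
N'(R_2)R_1=N'(R_2)\big[Ae^{ia_2^2t}e^{ike_0\cdot x}\big]+o(m)\qquad\mbox{in $L^2$.}
$$
Since $A'=-iEA+O(m/|t|)$, the system \eqref{system} gives
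$$
(i\partial_t+\Delta+N'(R_2))P_2=-N'(R_2)R_1+o(m)\qquad\mbox{in $L^2$.}
$$
The same holds with the indices exchanged. This includes the case $a_1<a_2$, since then $|R_1R_2|\lesssim me^{-(a_2-a_1)|x|/2}$ and $\|N'(R_1)R_2\|=o(m)$.

Furthermore, $(N'(R)-N'(R_j))P_j=o(m)$ in $L^2$ because the solitons separate, and $\|BP_j\|\lesssim\|w\|\,\|P_j\|_{L^\infty}\lesssim m^2$. By \eqref{inter}, $r=w-P_1-P_2$ thus solves the equation of Lemma \ref{linear} with $\|H\|=o(m)$. Hence $\|r\|=o(m)$.
\end{proof}

\subsection{The nonlinear term}
Let $\mathcal N=N(u)-N(R_1)-N(R_2)$. By \eqref{inter} and Taylor's formula,
\begin{equation}\label{split}
\begin{aligned}
\mathcal N&=N'(R_2)(R_1+w)+N'(R_1)(R_2+w)+\mathcal E,\\
|\mathcal E|&\lesssim|R_1R_2|\big(|R_1R_2|+|w|\big)+|w|^2\min(1,|R|+|w|).
\end{aligned}
\end{equation}
Suppose that $0<b_1<2a_2$ and $|b_1e-ae_0|<2a_2$. Then \eqref{R1R2}, \eqref{plane} and \eqref{wexp} give
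\begin{equation}\label{main}
N'(R_2)(R_1+w)=e^{ia_2^2t}\big(A\Phi+\overline{A\Phi^*}\big)+o(m)\quad\mbox{in $L^1\big((1+e^{b_1x_1})dx\big)$.}
\end{equation}

\section{From the absence of ejection to exponential decay}\label{secdecay}

Let $\chi(t)$ be smooth, equal to $1$ for $t\leq-1$ and to $0$ for $t\geq0$. The function $z=u-\chi R$ solves
$$
(i\partial_t+\Delta)z=F=-N(z)+F_0,
$$
and both $z$ and $F$ are bounded in $H^1$. The source $F_0$ vanishes for $t\geq0$ and is $O(|R_1|+|R_2|)$ for $-1\leq t\leq0$. For $t\leq-1$, it satisfies $|F_0|\lesssim|R||w|+|\mathcal I|$.

Define $\nu_*=\max(0,-e\cdot v)$ and the weights
$$
\omega_{b,\xi}(t,x)=e^{b(x_1-2\xi t)}.
$$
By \eqref{wexp}, $\|e^{bx_1}F_0\|\lesssim e^{2b\nu_*|t|}m(t)$ for $t\leq-1$ and $0<b<a$. Therefore
\begin{equation}\label{F0}
\omega_{b,\xi}F_0\in L^1_tL^2_x\qquad\mbox{if $0<b<a$ and $b(\xi+\nu_*)<a\nu$.}
\end{equation}
We also record that
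\begin{equation}\label{moment}
\int|x||z(t)|^2\,dx\lesssim1+\max(t,0).
\end{equation}
Indeed, since $N(z)\bar z$ is real, the time derivative of $\int\min(|x|,L)|z|^2$ is bounded by a multiple of $\|z\|(\|\nabla z\|+\|xF_0\|)$, uniformly in $L$. This quantity is bounded, and integrable at $-\infty$.

We say that $(P_K)$ holds if, for some $\sigma>0$,
\begin{equation}\tag{$P_K$}
\|u\|_{S(\{t\geq T,\ x_1>2Kt\})}\lesssim T^{-\sigma}\qquad\mbox{for $T\geq1$,}
\end{equation}
and if in addition $u\in L^2(\{t\geq0,\ x_1>2Kt\})$ in the case $d=n=1$. The aim of this section is the following proposition.

\begin{proposition}\label{decay}
Assume $(P_K)$. Then $\omega_{b,\xi}z\in S(\R^{1+d})$ whenever
$$
0<b<a,\qquad \xi>K,\qquad b(\xi+\nu_*)<a\nu.
$$
\end{proposition}

\subsection{Polynomial decay}
We first show that $(P_K)$ holds if either theorem fails.

\begin{lemma}\label{poly}
\begin{itemize}
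\item[(i)] Let $d\geq2$ or $n\geq2$. If $\|u(t)\|_{L^2(x_1>2K_0t)}\to0$ as $t\to+\infty$, then $(P_K)$ holds for all $K>K_0$.
\item[(ii)] Let $d=1$. If $\|u(t)\|_{L^2(x_1>2Kt)}\lesssim t^{-\sigma}$ with $\sigma>\frac12$, then $(P_K)$ holds.
\end{itemize}
\end{lemma}

\begin{proof}
For (ii), the Gagliardo-Nirenberg inequality on a half line gives $\int_{x_1>2Kt}|u|^6\lesssim t^{-4\sigma}$. For (i), boost so that $K_0=0$, and define
$$
Y_\delta(T)=\sup_{t\geq T}\int_{x_1>\delta t}|u|^2\,dx,\qquad \Sigma_\delta(T)=\int_T^{2T}\!\!\int_{x_1>\delta t}|u|^q\,dx\,dt.
$$
Below, $0\leq\delta<\delta'$ and $T$ is large. Since $q>2$, we can fix $\kappa\in(0,\frac12)$ such that $1-\kappa<q(\frac12-\kappa)$.

\step{From the mass to the Strichartz norm.} We claim that
\begin{equation}\label{claimA}
\Sigma_{\delta'}(T)\lesssim T^{1-\kappa}\big(Y_\delta(T)^{q/2}+T^{-q(\frac12-\kappa)}\big).
\end{equation}
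Let $I\subset[T,2T]$ be an interval of length $T^\kappa$. There are $\gtrsim T$ disjoint strips $\{c<x_1<c+1\}$ which lie between $x_1=\delta t$ and $x_1=\delta't$ for all $t\in I$. On one of them,
$$
\int_I\|u\|^2_{H^1(\rm strip)}\,dt\lesssim T^{\kappa-1}.
$$
Let $\psi(x_1)$ increase from $0$ to $1$ across this strip. Then $\psi u$ solves \eqref{NLS} on $I$, up to an error of size $O(T^{\kappa-\frac12})$ in $L^1_tL^2_x$. Its mass is at most $Y_\delta(T)$, which is small. By \eqref{crit}, the Strichartz estimates and a continuity argument,
$$
\|\psi u\|_{L^q(I\times\R^d)}\lesssim Y_\delta(T)^{1/2}+T^{\kappa-\frac12}.
$$
Summing the $q$-th powers over $T^{1-\kappa}$ such intervals gives \eqref{claimA}.

\step{From the Strichartz norm to the mass.} We claim that, for $0<\sigma<1$,
\begin{equation}\label{claimB}
\Sigma_\delta(T)\lesssim T^{1-\sigma}\quad\Longrightarrow\quad Y_{\delta'}(T)\lesssim T^{-\sigma}.
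\end{equation}
Let $\phi\neq0$ be smooth and convex, with $\phi(s)=0$ for $s\leq\delta$ and $\phi''$ supported in $(\delta,\delta')$. The quantity
$$
V(t)=\int t\,\phi(x_1/t)|u|^2\,dx
$$
is finite by \eqref{moment}. Its derivative is bounded by a multiple of $\int_{x_1>\delta t}(|u|^2+|u||\nabla u|)$, so that $V'(t)\to0$ as $t\to\infty$.

Let $\mathsf p(s)=sg(s)-\int_0^sg$, and note that $|\mathsf p(|u|^2)|\lesssim|u|^q$. The virial identity reads
$$
V''=\frac1t\int\phi''\Big(\frac{x_1}t\Big)\Big[\Big|2\partial_1u-i\frac{x_1}tu\Big|^2-2\mathsf p(|u|^2)\Big]dx-\frac1{t^3}\int\phi^{(4)}\Big(\frac{x_1}t\Big)|u|^2\,dx.
$$
Hence $-V''\lesssim t^{-1}\int_{x_1>\delta t}|u|^q+t^{-3}$. Integrating from $+\infty$ gives $V'\leq Ct^{-\sigma}$, and then $V\lesssim t^{1-\sigma}$. This proves \eqref{claimB}.

\step{Iteration.} Suppose that $Y_\delta\lesssim T^{-\sigma}$ with $\sigma\geq0$. By \eqref{claimA} and \eqref{claimB}, $Y_{\delta'}\lesssim T^{-\sigma'}$ for all $\delta'>\delta$ and $\sigma'<\min(1,\sigma+\kappa)$. After finitely many steps we reach $\sigma>1-\kappa$, with $\delta$ as small as we wish. Then \eqref{claimA} bounds $\Sigma_{\delta'}(T)$ by a negative power of $T$, and we sum over dyadic intervals.
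\end{proof}

\subsection{Exponential decay at a small rate}

\begin{lemma}\label{small}
Assume $(P_K)$ and let $\xi>K$. Then $\omega_{b,\xi}z\in S(\R^{1+d})$ for all sufficiently small $b>0$.
\end{lemma}

\begin{proof}
Boost so that $K=0$. For large $L$ and $0<\rho\leq1$, let
$$
D_\rho=\{t\geq-L,\ x_1\geq\rho(t+2L)\},\qquad y(\rho)=\|z\|_{S(D_\rho)},\qquad \Lambda=\rho^2L.
$$
We will show that $y(\rho)\leq e^{-c\Lambda}$ if $\Lambda\geq C\log L$. All constants are independent of $L$ and $\rho$. By \eqref{F0} with $b$ small, and by \eqref{crit},
\begin{equation}\label{gain}
\|\mathbf 1_{D_\rho}F_0\|_{L^1_tL^2_x}\lesssim e^{-c\rho L},\qquad \|N(z)\|_{L^{q'}(D_\rho)}\lesssim y(\rho)^p,
\end{equation}
with $p=q-1$. In the case $d=n=1$, the same holds with $p=2$, because $\|z^3\|_{L^{6/5}}\leq\|z\|_{L^6}^2\|z\|_{L^2}$ and the norm of $z$ in $L^2(D_\rho)$ is bounded. Fix $\lambda\in(0,1)$ such that $p\lambda^2>1$.

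\step{A first bound.} If $\Lambda\geq1$, then $D_\rho\subset\{x_1\geq\sqrt L\}$. For $|t|\geq L^\varepsilon$ we use $(P_K)$ and \eqref{wexp}. For $|t|\leq L^\varepsilon$ we use \eqref{moment} and the $H^1$ bound. Taking $\varepsilon$ small, we get, for some $\sigma_1>0$,
\begin{equation}\label{base}
y(\rho)\lesssim L^{-\sigma_1}.
\end{equation}

\step{Fast and slow waves.} Let $\xi_*=(1+\lambda)\rho/4$, and let $\Pi$ be the Fourier multiplier with symbol $\varpi(\xi_1-\xi_*)$, where
$$
\varpi(s)=\sqrt{L/\pi}\int_0^\infty e^{-L(s-s')^2}ds'.
$$
It is an average of projections on half spaces in frequency, so it is bounded on $L^q$ uniformly. We claim that, for $-L\leq t\leq t'$,
\begin{equation}\label{offdiag}
\Big\|\mathbf 1_{x_1\geq\rho(t+2L)}\,\Pi\,e^{i(t-t')\Delta}\,\mathbf 1_{x_1\leq\lambda\rho(t'+2L)+1}\Big\|_{L^2\to L^2}\lesssim e^{-c\Lambda},
\end{equation}
and that the same holds with $1-\Pi$ in place of $\Pi$ if $-L\leq t'\leq t$.

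To see it, boost by $\xi_*$. The two half spaces are then at distance $hM-1$, where
$$
h=(1-\lambda)\rho/2,\qquad M=t+t'+4L\geq\max(2L,|t-t'|).
$$
We have $|\varpi(s+ib)|\leq e^{Lb^2-Ls_-^2}$, with $s_-=\max(0,-s)$. After conjugation by $e^{bx_1}$, the symbol of $\Pi e^{i(t-t')\Delta}$ is therefore bounded by
$$
\sup_s\,e^{Lb^2-Ls_-^2+2b|t-t'|s_-}\leq e^{2b^2M^2/L}.
$$
The left-hand side of \eqref{offdiag} is thus at most $e^{2b^2M^2/L-b(hM-1)}$. The choice $b=hL/(4M)$ gives $O(e^{-h^2L/8})$. The proof for $1-\Pi$ is identical, since $1-\varpi(s)=\varpi(-s)$.

\step{The recursive inequality.} For $T\geq L$ and $-L\leq t\leq T$, Duhamel's formula gives
\begin{align*}
z(t)={}&(1-\Pi)\Big[e^{i(t+L)\Delta}z(-L)-i\int_{-L}^te^{i(t-t')\Delta}F\,dt'\Big]\\
&+\Pi\Big[e^{i(t-T)\Delta}z(T)+i\int_t^Te^{i(t-t')\Delta}F\,dt'\Big].
\end{align*}
With a smooth cutoff of width one, split $F$ and $z(T)$ into a part supported in $D_{\lambda\rho}$ and a part supported in $\{x_1\leq\lambda\rho(t+2L)+1\}$.

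By the Strichartz estimates, \eqref{gain}, \eqref{wexp} and $(P_K)$, the first parts and $z(-L)$ contribute $O(y(\lambda\rho)^p+e^{-c\Lambda}+T^{-\sigma})$ to the $S$ norm. By \eqref{offdiag}, the second parts contribute $O(Te^{-c\Lambda})$ in $L^\infty_tL^2_x$ on $D_\rho$. They are $O(T)$ in $L^\infty_tH^1_x$, hence $O(T^2e^{-c'\Lambda})$ in $L^q(D_\rho\cap\{t\leq T\})$. Finally, times $t\geq T$ contribute $O(T^{-\sigma})$ to $y(\rho)$.

Choose $T=e^{c'\Lambda/4}$. We have $T\geq L$ if $\Lambda\geq C_1\log L$, with $C_1=4/c'$. In this range we obtain, for some $c_1>0$,
\begin{equation}\label{rec}
y(\rho)\leq Cy(\lambda\rho)^p+Ce^{-c_1\Lambda}.
\end{equation}
Take $0<c_2<\min(c_1,\sigma_1/C_1)$ and $L$ large. By \eqref{base}, $y(\rho)\leq e^{-c_2\Lambda}$ if $\lambda^2C_1\log L\leq\Lambda\leq C_1\log L$. Since $p\lambda^2>1$, \eqref{rec} propagates this bound from $\lambda\rho$ to $\rho$. It therefore holds whenever $\Lambda\geq C_1\log L$.

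\step{Conclusion.} Let $\rho=\min(1,\xi)$. The region $\{x_1-2\xi t\geq3\xi L\}$ is contained in $D_\rho\cup\{t\leq-L\}$, where the $S$ norm of $z$ is $O(e^{-cL})$. Summing over $L$ controls $\omega_{b,\xi}z$ on $\{x_1-2\xi t\geq C\}$, for small $b$. On the complement the weight is bounded. There, $z$ has finite $S$ norm on $\{t\leq0\}\cup\{x_1>0\}$, while $\omega_{b,\xi}\leq e^{-2b\xi t}$ on $\{t>0,\ x_1\leq0\}$.
\end{proof}

\subsection{Proof of Proposition \ref{decay}}
Let $J$ be a bounded open interval with $\inf J>K$. We say that $b_0$ is \emph{good} if $\omega_{b,\xi}z\in S(\R^{1+d})$ for all $0<b<b_0$ and $\xi\in J$. Lemma \ref{small}, applied to the endpoints of $J$, shows that small numbers are good. It suffices to prove that, if $b_0$ is good, then so is any $b_1$ with
$$
b_0<b_1\leq\tfrac q2b_0,\qquad b_1\leq a,\qquad b_1(\sup J+\nu_*)\leq a\nu.
$$

Since $|N(z)|\lesssim|z|^{q/2}$, we have $\omega_{b,\xi}N(z)\in L^2_{t,x}$ for $b<b_1$ and $\xi\in J$. As $J$ is open, we can insert a factor $e^{\varepsilon|t|}$. Together with \eqref{F0}, this gives
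$$
\omega_{b,\xi}F\in L^1_tL^2_x\qquad\mbox{for $0<b<b_1$ and $\xi\in J$.}
$$
For $\zeta=(s+ib,\xi')$, consider
\begin{equation}\label{Zpm}
\begin{aligned}
Z_+(t,\zeta)&=i\int_t^\infty e^{i\zeta^2(t'-t)}\widehat F(t',\zeta)\,dt'&&\mbox{if $s>\inf J$},\\
Z_-(t,\zeta)&=-i\int_{-\infty}^te^{i\zeta^2(t'-t)}\widehat F(t',\zeta)\,dt'&&\mbox{if $s<\sup J$}.
\end{aligned}
\end{equation}
As $|e^{i\zeta^2t}|=e^{-2bst}$, these are holomorphic functions of $s+ib$ for $0<b<b_1$, with values in $L^2(d\xi')$. If $b<b_0$, both are equal to $\widehat z(t,\zeta)$, because the boundary terms at $t'=\pm\infty$ in Duhamel's formula vanish. They thus agree for $s\in J$, and define a holomorphic function on the whole strip $0<b<b_1$.

Fix $\xi\in J$, and boost so that $\xi=0$. Use $Z_+$ for $s>0$ and $Z_-$ for $s<0$. The $L^2$ norms on horizontal lines are locally bounded in $b$, so the Paley-Wiener theorem identifies this function with $\widehat z(t,\zeta)$. In other words,
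$$
e^{bx_1}z(t)=i\int_t^\infty U(t-t')\Pi_+e^{bx_1}F\,dt'-i\int_{-\infty}^tU(t-t')\Pi_-e^{bx_1}F\,dt',
$$
where $\Pi_\pm$ projects on $\pm\xi_1>0$ and $U(\tau)=e^{ib^2\tau}e^{-2b|\tau||D_1|}e^{i\tau\Delta}$. The Poisson semigroup is a contraction on $L^2$ and on $L^q$. The Strichartz and Minkowski inequalities then give $e^{bx_1}z\in S(\R^{1+d})$, so $b_1$ is good. \qed

\section{Singularities of the Fourier transform}\label{secsing}

Assume that Theorem \ref{thm1} or Theorem \ref{thm2} fails. By Lemma \ref{poly}, $(P_K)$ holds for some $K\in(0,\nu)$, so Proposition \ref{decay} applies. We have $\nu_*=0$ in the first case and $\nu_*=\nu$ in the second. Fix $K_1\in(K,\nu)$ and a small $\delta>0$, and write $\zeta=(\xi+ib,\xi')$ with $\xi'$ real.

\subsection{Analytic continuation from the future}
Let $0<b<a+\delta$. The pair $(b/2,K_1)$ satisfies the conditions of Proposition \ref{decay}, hence
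$$
\int e^{bx_1}|N(u)|\,dx\lesssim\|e^{bx_1/2}u\|^2\lesssim e^{2bK_1t}\qquad\mbox{for $t\geq-1$.}
$$
With $v_1=v$ and $v_2=0$, the function
\begin{equation}\label{G}
G(\zeta)=-i\int_{-1}^\infty e^{i\zeta^2t}\widehat{N(u)}(t,\zeta)\,dt-e^{-i\zeta^2}\sum_{j=1,2}\frac{\widehat{N(R_j)}(-1,\zeta)}{(\zeta-v_j)^2+a_j^2}
\end{equation}
is therefore meromorphic in $\xi+ib$ on $\{\xi>K_1,\ 0<b<a+\delta\}$. Away from the zeros of the denominators, it is holomorphic, and continuous in $\xi'$.

By the equation for $Q_j$, the $j$-th fraction equals $\widehat{R_j}(-1,\zeta)$ if $b<a$. By Duhamel's formula from $+\infty$, as in \eqref{Zpm},
\begin{equation}\label{Gw}
G(\zeta)=e^{-i\zeta^2}\widehat w(-1,\zeta)\qquad\mbox{for small $b$ and almost every $(\xi,\xi')$ with $\xi>K_1$.}
\end{equation}
We will show that the behavior of $u$ at $-\infty$ forces $G$ to have an additional singularity. It will be useful that $\Omega=2\Re E=2(a_2^2-a^2+\nu^2)$ is positive.

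\subsection{Proof of Theorem \ref{thm1}}

\step{Weighted bounds for $\mathcal N$.} Since $e\cdot e_0>0$, \eqref{main} holds with $b_1=a+\delta$. We claim that the other terms in \eqref{split} satisfy
\begin{equation}\label{rest}
\int e^{bx_1}\big(|N'(R_1)(R_2+w)|+|\mathcal E|\big)dx=o(m)\qquad\mbox{uniformly for $|b-a|\leq\delta$.}
\end{equation}
Recall that $e\cdot X(t)=-2(e\cdot v)|t|+O(1)$.
\begin{itemize}
\item By \eqref{R1R2}, $|R_1|^2|R_2|\lesssim m^{1-\varepsilon}|R_1|^{1+\varepsilon}$. This term contributes $O(m^{1-\varepsilon}e^{b\,e\cdot X})$, which is $o(m)$ if $\varepsilon=e\cdot v/(4\nu)$ and $\delta<\varepsilon a$.
\item The term $|R_1|^2|w|$ contributes at most $\|e^{bx_1}R_1^2\|\,\|w\|=o(m)$.
\item We have $|R_1R_2|\lesssim m^{1/4}(|R_1|^{3/2}+|R_2|^{3/2})$, so that $\|e^{bx_1}R_1R_2\|\lesssim m^{1/4}$. Also $\|R_1R_2\|+\|w\|\lesssim m^{7/8}$. This handles the first term in the bound for $\mathcal E$.
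\item Proposition \ref{decay} with the pair $(b/2,3\nu/2)$ gives $\int e^{bx_1}|w|^2\lesssim e^{-3b\nu|t|}=o(m)$.
\end{itemize}
This proves \eqref{rest}. Moreover $\|\mathcal N\|_{L^1}\lesssim m$ by \eqref{split}. Hence $\int e^{bx_1}|\mathcal N|\lesssim m$ for all $0\leq b\leq a+\delta$.

\step{Analytic continuation from the past.} For $t\leq-1$ we have $z=w$ and $F=-\mathcal N$. By \eqref{Gw} and the formula for $Z_-$ in \eqref{Zpm},
\begin{equation}\label{past}
G(\zeta)=i\int_{-\infty}^{-1}e^{i\zeta^2t}\,\widehat{\mathcal N}(t,\zeta)\,dt
\end{equation}
for small $b$, $K_1<\xi<\nu+1$, and almost every $\xi'$. By continuity, this holds for every $\xi'$. The integral converges, and is holomorphic in $\xi+ib$, on the connected set
$$
\mathcal U=\{K_1<\xi<\nu+1,\ 0<b<a+\delta,\ b\xi<a\nu\}.
$$
Thus \eqref{past} holds on $\mathcal U$.

\step{The singularity.} Let $\zeta_0=(\sqrt{k^2-\xi'^2},\xi')$. By Lemma \ref{amplitude}, we can fix an arbitrarily small $\xi'\neq0$ such that $\widehat\Phi(\zeta_0)\neq0$. At $\zeta_0$, the denominators in \eqref{G} are
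$$
k^2+a_2^2\qquad\mbox{and}\qquad 2\nu(k-\zeta_0\cdot e_0).
$$
The first one is not real. The second one is nonzero for small $\xi'\neq0$, whether or not $e=e_0$. Hence $G$ is holomorphic in $\xi+ib$ near $\zeta_0$.

Use $\eta=i(\zeta^2-k^2)$ as a holomorphic coordinate near $\zeta_0$, with $\xi'$ fixed. Small $\eta>0$ correspond to points of $\mathcal U$, since then $b\xi=a\nu-\eta/2$. For such $\eta$, \eqref{main}, \eqref{rest} and \eqref{past} give
$$
G=i\int_{-\infty}^{-1}|t|^{-\frac{d-1}2}e^{\eta t}\Big(A_0\widehat\Phi(\zeta)+c(\eta)e^{i\Omega t}+\varepsilon(t,\eta)\Big)dt.
$$
Here $c$ and $\varepsilon(t,\cdot)$ are holomorphic and uniformly bounded on a fixed disc around $0$, and $\varepsilon(t,\cdot)\to0$ uniformly as $t\to-\infty$.

Differentiate $d$ times in $\eta$, and let $\eta\to0^+$. The terms where some derivative does not fall on $e^{\eta t}$ are $O(\eta^{-\frac{d+1}2})$, by Cauchy's estimates. The same bound holds for the remaining term containing $e^{i\Omega t}$, after an integration by parts in $t$. We are left with
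$$
\partial_\eta^dG=\Big(i(-1)^d\,\Gamma\big(\tfrac{d+3}2\big)A_0\widehat\Phi(\zeta_0)+o(1)\Big)\eta^{-\frac{d+3}2}.
$$
This is unbounded, which contradicts the holomorphy of $G$ at $\eta=0$. \qed

\subsection{Proof of Theorem \ref{thm2}}
Here $x=x_1$, $e_0=-1$ and $v=-\nu$, so that $X=2\nu|t|+x_0$ and $m$ is comparable to $e^{-aX}$. The wave reflected by $R_2$ must now cross $R_1$. To account for this, we replace plane waves by generalized eigenfunctions of the first soliton. Let
$$
\mathcal Z=\big\{\nu>0:\ \mathfrak r_2(\nu+ia)\,\mathfrak t_1(2\nu+ia)=0\big\}\cup\big\{a\sqrt{3/5}\big\}.
$$
By Lemma \ref{oned}, this set has no accumulation point in $(0,\infty)$. Assume $\nu\notin\mathcal Z$.

\step{The distorted test function.} For $\zeta=\xi+ib$ with $\xi>K_1$ and $0<b\leq a$, let $\kappa=\zeta+\nu$, and let $(\alpha_1,\beta_1)=\Psi_{-\kappa}$ be associated to $Q_1$. Write $y=x-X$ and $R_1=\Theta\,Q_1(y)$, and set
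$$
(\varphi_1,\varphi_2)=e^{i\gamma-i\kappa x_0}e^{i(a^2+\kappa^2)t}\big(\overline\Theta\,\alpha_1(y),\,-\Theta\,\beta_1(y)\big).
$$
The normalization is such that
\begin{equation}\label{phi}
\varphi_1=e^{-i\zeta x+i\zeta^2t}\,e^{i\kappa y}\alpha_1(y),\qquad |\varphi_2|=e^{b(x-2\xi t)}\,|e^{i\kappa y}\beta_1(y)|.
\end{equation}
By Lemma \ref{oned}, both functions are $O(e^{b(x-2\xi t)})$. Define
$$
I(t,\zeta)=\int(\varphi_1w+\varphi_2\bar w)\,dx.
$$
The operator $\operatorname{diag}(1,-1)\HH$ is symmetric, so this pairing is conserved by the flow linearized around $R_1$. By \eqref{split},
$$
\partial_tI=i\int(\varphi_1H-\varphi_2\overline H)\,dx,\qquad H=N'(R_2)(R_1+w)+N'(R_1)R_2+\mathcal E.
$$
For small $b$ and $\xi<\nu+1$, Proposition \ref{decay} justifies this computation and shows that $I(t,\zeta)\to0$ as $t\to-\infty$.

The difference $I(-1,\zeta)-e^{-i\zeta^2}\widehat w(-1,\zeta)$ is the pairing of $w$ with the $L^2$ part of \eqref{Psi}. It is holomorphic for $0<b<2a$. The denominators in \eqref{G} do not vanish for $\xi>K_1$. By \eqref{Gw}, $I(-1,\cdot)$ thus extends holomorphically to $\{\xi>K_1,\ 0<b<a+\delta\}$, which contains $k$.

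\step{The error term.} We claim that $\int(1+e^{ax})|\mathcal E|\,dx=o(m)$. Without the weight $e^{ax}$ this is clear. With it, we argue as follows.
\begin{itemize}
\item Since $a_2>a$, we have $\|e^{ax}R_1R_2\|\lesssim m^\varepsilon$ for some $\varepsilon>0$. Also $\|R_1R_2\|+\|w\|\lesssim m^{1-\varepsilon/2}$.
\item The function $e^{ax}|R|$ is bounded for $x\leq X/2$, and is $O(m^{-1})$ everywhere. Since $P_1=0$, \eqref{wexp} gives $\|w\|_{L^2(x\geq X/2)}=o(m)$. Hence $\int e^{ax}|R||w|^2=o(m)$.
\item We have $\|w\|_{L^\infty}\lesssim m^{1/2}$. Proposition \ref{decay}, with the pair $(a/2,\xi_0)$ and $\xi_0<\nu$ close to $\nu$, gives $\|e^{ax/2}w\|^2\lesssim m^{3/4}$. Hence $\int e^{ax}|w|^3=o(m)$.
\end{itemize}

\step{The term $N'(R_1)R_2$.} If $a_2>2a$, then $\int(1+e^{ax})|R_1|^2|R_2|\,dx=o(m)$. If $a_2\leq2a$, we replace $Q_2(x)$ by its tail $c\,e^{-a_2x}$ on the whole line. The error is $O(m^2)$ in $L^1(e^{bx}dx)$, locally uniformly in $b\in(0,a]$.

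After this replacement, $\overline\Theta R_2$ is a constant multiple of $e^{ik_2y-i(a^2+k_2^2)t}$, with $k_2=\nu+ia_2$. The contribution to $\partial_tI$ is then exactly $c_+(\zeta)e^{\lambda_+t}+c_-(\zeta)e^{\lambda_-t}$, where
$$
\lambda_+=i(\kappa^2-k_2^2),\qquad \lambda_-=i\big(\kappa^2+2a^2+\overline{k_2}^{\,2}\big).
$$
By Lemma \ref{oned}, the coefficients $c_\pm$ are holomorphic for $b<a$ and locally bounded up to $b=a$. At $\zeta=k$ we have $\Im\lambda_+>0$. Furthermore, $\lambda_-$ vanishes there only if $a_2=2a$ and $5\nu^2=3a^2$, which we excluded. We set $c_\pm=0$ if $a_2>2a$.

\step{The singularity.} For the term $N'(R_2)(R_1+w)$, we use \eqref{main} with $b_1=a$, together with \eqref{phi} and Lemma \ref{oned} (i). With $\eta=i(\zeta^2-k^2)$, we find altogether
$$
\partial_tI=c_+e^{\lambda_+t}+c_-e^{\lambda_-t}+ie^{\eta t}\Big(A_0\,\mathfrak t_1(\kappa)\widehat\Phi(\zeta)+c(\zeta)e^{i\Omega t}+o(1)\Big)
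$$
as $t\to-\infty$. This holds locally uniformly in $\{\xi>K_1,\ 0<b\leq a\}$, and $c$ is locally bounded there.

Integrate over $(-\infty,-1]$ for small $b$. Then continue meromorphically to the set $\{K_1<\xi<\nu+1,\ 0<b<a,\ b\xi<a\nu\}$, on which $\Re\eta>0$. The first two terms give $c_\pm e^{-\lambda_\pm}/\lambda_\pm$. Finally, let $\zeta=\nu+ib$ with $b\to a^-$, so that $|\eta|\lesssim\Re\eta\to0$. Since $\widehat\Phi(k)=-2ik\,\mathfrak r_2(k)$, we obtain
$$
\eta\,I(-1,\zeta)\longrightarrow2kA_0\,\mathfrak t_1(2\nu+ia)\,\mathfrak r_2(\nu+ia)\neq0.
$$
This contradicts the holomorphy of $I(-1,\cdot)$ at $k$. \qed

\subsection{Proof of Corollary \ref{cor}}
Suppose that $u$ converges in $L^2$ to a sum of solitons with velocities $2v_j^+$, and that $K>\max_je\cdot v_j^+$. Then $\|u(t)\|_{L^2(e\cdot x>2Kt)}$ tends to zero, at the same rate up to an exponentially small error. It therefore suffices to find a direction $e$ allowed by the theorems such that $e\cdot v_j^+<\nu$ for all $j$.

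Assume that the collision is elastic, and let $\theta=\|Q_1\|^2/(\|Q_1\|^2+\|Q_2\|^2)$. The conservation of momentum and energy gives, for some unit vector $e'$,
$$
v_1^+=\theta v+(1-\theta)\nu e',\qquad v_2^+=\theta v-\theta\nu e'.
$$
Thus $e\cdot v_j^+\leq\theta\,e\cdot v+\max(\theta,1-\theta)\nu$. This is less than $\nu$ if $d\geq2$ and $e\cdot v$ is small and positive, and also if $d=1$ and $e=-v/\nu$.

Finally, let $d\geq3$, and let $v_1^+,v_2^+$ be arbitrary and possibly equal. There is a unit vector orthogonal to both $v$ and $v_1^+-v_2^+$, whose scalar product with $v_1^+$ is nonpositive. Tilting it slightly towards $v$ gives the desired direction $e$. \qed

\begin{thebibliography}{99}

\bibitem{AFS} W. K. Abou Salem, J. Fr\"ohlich and I. M. Sigal. Colliding solitons for the nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.} 291 (2009).

\bibitem{BL} H. Berestycki and P.-L. Lions. Nonlinear scalar field equations, I. \emph{Arch. Rational Mech. Anal.} 82 (1983).

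\bibitem{BP} V. Buslaev and G. Perelman. Scattering for the nonlinear Schr\"odinger equation: states that are close to a soliton. \emph{St. Petersburg Math. J.} 4 (1993).

\bibitem{Cazenave} T. Cazenave. \emph{Semilinear Schr\"odinger equations}. Courant Lecture Notes 10, 2003.

\bibitem{CG} C. Collot and P. Germain. Asymptotic stability of solitary waves for one dimensional nonlinear Schr\"odinger equations. arXiv preprint, 2023.

\bibitem{CS} P. Constantin and J.-C. Saut. Local smoothing properties of dispersive equations. \emph{J. Amer. Math. Soc.} 1 (1988).

\bibitem{CF} R. C\^ote and X. Friederich. On smoothness and uniqueness of multi-solitons of the non-linear Schr\"odinger equations. \emph{Comm. Partial Differential Equations} 46 (2021).

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle. Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations. \emph{Rev. Mat. Iberoam.} 27 (2011).

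\bibitem{Germain} P. Germain. A review on asymptotic stability of solitary waves in nonlinear dispersive problems in dimension one. arXiv:2410.04508.

\bibitem{GJLS} F. Gesztesy, C. K. R. T. Jones, Y. Latushkin and M. Stanislavova. A spectral mapping theorem and invariant manifolds for nonlinear Schr\"odinger equations. \emph{Indiana Univ. Math. J.} 49 (2000).

\bibitem{Graf} G. M. Graf. Asymptotic completeness for $N$-body short-range quantum systems: a new proof. \emph{Comm. Math. Phys.} 132 (1990).

\bibitem{IK} A. Ionescu and C. Kenig. $L^p$ Carleman inequalities and uniqueness of solutions of nonlinear Schr\"odinger equations. \emph{Acta Math.} 193 (2004).

\bibitem{KPV} C. Kenig, G. Ponce and L. Vega. On unique continuation for nonlinear Schr\"odinger equations. \emph{Comm. Pure Appl. Math.} 56 (2003).

\bibitem{KS} J. Krieger and W. Schlag. Stable manifolds for all monic supercritical focusing nonlinear Schr\"odinger equations in one dimension. \emph{J. Amer. Math. Soc.} 19 (2006).

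\bibitem{Lehmann} H. Lehmann. Analytic properties of scattering amplitudes as functions of momentum transfer. \emph{Nuovo Cimento} 10 (1958).

\bibitem{LL} Y. Li and J. L\"uhrmann. Asymptotic stability of solitary waves for the 1D focusing cubic Schr\"odinger equation under even perturbations. arXiv preprint, 2024.

\bibitem{MartelICM} Y. Martel. Interaction of solitons from the PDE point of view. \emph{Proceedings of the ICM}, Rio de Janeiro, 2018.

\bibitem{Martel24} Y. Martel. Asymptotic stability of small standing solitary waves of the one-dimensional cubic-quintic Schr\"odinger equation. \emph{Invent. Math.} 237 (2024).

\bibitem{MM06} Y. Martel and F. Merle. Multi solitary waves for nonlinear Schr\"odinger equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23 (2006).

\bibitem{MM11a} Y. Martel and F. Merle. Description of two soliton collision for the quartic gKdV equation. \emph{Ann. of Math.} 174 (2011).

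\bibitem{MM11b} Y. Martel and F. Merle. Inelastic interaction of nearly equal solitons for the quartic gKdV equation. \emph{Invent. Math.} 183 (2011).

\bibitem{MM15} Y. Martel and F. Merle. On the nonexistence of pure multi-solitons for the quartic gKdV equation. \emph{Int. Math. Res. Not.} (2015).

\bibitem{MM18} Y. Martel and F. Merle. Inelasticity of soliton collisions for the 5D energy critical wave equation. \emph{Invent. Math.} 214 (2018).

\bibitem{Merle} F. Merle. Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity. \emph{Comm. Math. Phys.} 129 (1990).

\bibitem{Moutinho} A. Moutinho. Collision of two solitons for 1d nonlinear Schr\"odinger equation with the same mass. arXiv preprint, 2024.

\bibitem{Munoz} C. Mu\~noz. On the inelastic two-soliton collision for gKdV equations with general nonlinearity. \emph{Int. Math. Res. Not.} (2010).

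\bibitem{Perelman} G. Perelman. Two soliton collision for nonlinear Schr\"odinger equations in dimension 1. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011).

\bibitem{Weinstein} M. I. Weinstein. Modulational stability of ground states of nonlinear Schr\"odinger equations. \emph{SIAM J. Math. Anal.} 16 (1985).

\bibitem{Widder} D. V. Widder. \emph{The Laplace transform}. Princeton University Press, 1941.

\bibitem{ZS} V. E. Zakharov and A. B. Shabat. Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media. \emph{Soviet Physics JETP} 34 (1972).

\end{thebibliography}

\end{document}
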